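# On Einstein Metrics Uniformly Close to Kähler Metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact Einstein 4-manifold with non-negative Einstein constant is conformally Kähler as soon as it is sufficiently $C^0$-close to a bounded conformal rescaling of some Kähler metric. We also show that it is Kähler as soon as it lies within a universal $C^0$-distance of some almost-Kähler metric. No bound on curvature, volume or Sobolev constants is assumed for either metric. The second result rests on a local estimate for the self-dual Weyl curvature which remains valid under collapse.

## 1. Introduction

Let $(M,h)$ be a connected Riemannian 4-manifold which is *Einstein*, with Ricci tensor $\lambda h$. Chen, LeBrun and Weber [CLW] constructed a conformally Kähler, Einstein metric on $\mathbb{CP}_2\#2\overline{\mathbb{CP}}_2$. LeBrun [L3] later proved that a compact Einstein 4-manifold which is conformally Kähler is either Kähler, or homothetic to that metric, or homothetic to the Page metric on $\mathbb{CP}_2\#\overline{\mathbb{CP}}_2$. Many other Einstein 4-manifolds with $\lambda>0$ are now known [LS, Oz], so one would like to know how little it takes to single out the conformally Kähler ones. We will give a criterion that involves no derivatives of $h$.

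For $K\ge 1$ and $\varepsilon>0$, say that $h$ is *$(K,\varepsilon)$-close* to a metric $g$ if there is a function $\phi:M\to[K^{-1},K]$ such that
$$(1+\varepsilon)^{-1}\phi g\le h\le(1+\varepsilon)\phi g .$$

**Theorem A.** *For every $K\ge1$ there is an $\varepsilon(K)>0$ with the following property. If $(M^4,h)$ is a compact Einstein manifold with $\lambda\ge0$, and $h$ is $(K,\varepsilon(K))$-close to a Kähler metric, then $h$ is conformally Kähler. Hence $h$ is Kähler–Einstein, or is homothetic to the Page metric or the Chen–LeBrun–Weber metric.*

The Kähler metric in the hypothesis is arbitrary, as are its complex structure and Kähler class. We do not claim that $h$ is Hermitian for that same complex structure.

A metric $g$ is *almost-Kähler* if $g=\omega(\cdot,J\cdot)$ for a symplectic form $\omega$ and an almost-complex structure $J$. We then orient $M$ by $\omega^2$. Sekigawa [Se] proved that compact almost-Kähler Einstein manifolds with $\lambda\ge0$ are Kähler. In dimension four, his theorem is stable in $C^0$, by a universal amount.

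**Theorem B.** *There is a universal $\varepsilon>0$ with the following property. If $(M^4,h)$ is a compact Einstein manifold with $\lambda\geq 0$, and $h$ is $(1,\varepsilon)$-close to an almost-Kähler metric, then $h$ is Kähler.*

The Page metric shows that some restriction on $\varepsilon$ is needed.

Theorem B comes from a local estimate which holds for either sign of $\lambda$. On an oriented Riemannian 4-manifold, let $Z\subset\Lambda^2$ be the bundle of self-dual 2-forms of length $\sqrt2$. The closed sections of $Z$ are exactly the compatible symplectic forms. Define the *symplectic defect* of a ball $B$ by
$$\delta(B)^2=\inf_{d\omega=0}\ \frac1{\operatorname{Vol}B}\int_B\operatorname{dist}(\omega,Z)^2\,d\mu ,$$
where $\omega$ ranges over the closed $L^2$ two-forms on $B$. This number is unchanged when the metric is multiplied by a constant.

**Theorem C.** *There are universal constants $\varepsilon,C>0$ with the following property. Let $B(p,r)$ be a relatively compact ball in an oriented Einstein 4-manifold. If $\delta(B)\le\varepsilon$ for every ball $B\subset B(p,r)$, then*
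$$|W_+|(p)\le C\,(r^{-2}+|\lambda|).$$

Here nothing is assumed about volume, topology or the $L^2$-norm of curvature. No such bound is possible for $W_-$, as small Eguchi–Hanson metrics show.

A metric that is $(1,\varepsilon)$-close to an almost-Kähler metric has $\delta(B)=O(\varepsilon)$ for all $B$. Letting $r\to\infty$, and using formula (1) below, we obtain:

**Corollary 1.** *There are universal constants $\varepsilon,C,c>0$ such that any complete Einstein 4-manifold which is $(1,\varepsilon)$-close to an almost-Kähler metric satisfies $|W_+|\le C|\lambda|$. In particular:*

- *if $\lambda=0$, its universal cover is hyper-Kähler;*
- *if it is compact and $\lambda=-3$, its volume is at least $c\,(2\chi+3\tau)\ge c$.*

When $\lambda<0$, our methods give an obstruction. It is an open problem whether a non-minimal surface of general type can carry an Einstein metric, but such a metric would have to keep its distance from the Kähler metrics.

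**Theorem D.** *Let $M$ be a non-minimal compact complex surface of general type, and let $K\ge1$. There is an $\varepsilon(M,K)>0$ such that no Einstein metric on $M$ is $(K,\varepsilon(M,K))$-close to a Kähler metric on $M$.*

The closest earlier criteria are curvature inequalities. LeBrun [L4] showed that a compact Einstein 4-manifold is conformally Kähler if $W_+(\omega,\omega)>0$ for a self-dual harmonic form $\omega$. Wu [Wu] obtained the same conclusion, in the simply connected case, from $\det W_+>0$; see also [L5, CD]. Wu's theorem is the last step in our proofs of Theorems A and B. LeBrun and Ozuch [LO] study Einstein metrics near a conformally Kähler orbifold, in a non-collapsed setting and with a hypothesis on the bubbles. Ghosh [Gh] proved that Ricci-flat almost-Kähler 4-manifolds with maximal volume growth and $L^2$ curvature are Kähler.

These results leave the main uniqueness questions of the subject open; §9 says where they stop.

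## 2. Strategy

An Einstein metric that is $C^0$-close to a *fixed* smooth metric is controlled by elliptic regularity. Our comparison metrics have no such uniformity, and the Einstein metrics might a priori collapse and bubble at the same time. We therefore work with the bundle $\Lambda^+$, whose curvature and Bochner formulas do not involve $W_-$.

Suppose that $W_+$ becomes large, and rescale where it is largest. A closed 2-form which is almost self-dual can be corrected, with no curvature assumption, to one which is exactly self-dual. The corrected form satisfies gradient estimates even when the volume collapses (§§3–4).

If the corrected form has almost constant length, it satisfies an approximate version of Sekigawa's identity (§5). This forces a definite amount of energy into every dyadic annulus, while also bounding the total energy. The contradiction proves Theorem C (§6).

When the length varies, Sekigawa's integrand loses its sign, and we use integrability instead. The Kähler condition survives bounded almost-everywhere limits, and it determines $W_+$ up to a constant and a small error (§7). This again excludes concentration of $W_+$, and leads to $\det W_+>0$ when $\lambda>0$ (§8).

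## 3. The Self-Dual Curvature

We write $\Delta=\operatorname{div}\operatorname{grad}$ on functions, and use the Hilbert–Schmidt norm on endomorphisms. On an oriented Einstein 4-manifold, put
$$R=W_++\tfrac{\lambda}{3}I:\Lambda^+\to\Lambda^+ ,$$
so that $\operatorname{tr}R=\lambda$. We recall some standard facts [Be, De].

The curvature $F$ of $\Lambda^+$ is self-dual and is algebraically equivalent to $R$. By the Bianchi identity, $F$ is divergence-free. The tensor $\nabla^*\nabla R$ is a universal quadratic expression in $R$. In the compact case,
$$2\pi^2(2\chi+3\tau)=\int_M|R|^2d\mu=\int_M\Big(|W_+|^2+\frac{\lambda^2}3\Big)d\mu. \tag{1}$$
Finally, a closed self-dual 2-form $\eta$ satisfies
$$\nabla^*\nabla\eta=2R\eta-2\lambda\eta. \tag{2}$$

A *controlled sequence* will mean a sequence of pointed oriented Einstein 4-manifolds $(M_i,h_i,p_i)$, with numbers $L_i\to\infty$, such that $B(p_i,L_i)$ is relatively compact and $|R|\le4$ on it. In particular $|\lambda_i|<7$. We write
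$$B(L)=B(p_i,L),\qquad V=\operatorname{Vol}B(1),$$
and usually omit the index $i$. We allow $V\to0$. By Bishop–Gromov, any ball of fixed radius centered in a fixed $B(L)$ has volume comparable to $V$.

For functions $T=T_i$ on a controlled sequence, we use three terms.

- $T$ is *bounded* if there is a $C$ such that, for each fixed $L$, we have $|T|\le C$ on $B(L)$ for all large $i$.
- $T\to0$ *uniformly* if $\sup_{B(L)}|T|\to0$ for each fixed $L$.
- $T\to0$ *in mean* if $\int_{B(L)}|T|\,d\mu=o(V)$ for each fixed $L$.

**Lemma 2.** *Suppose that $|\nabla T|$ is bounded.*

*(a) If $T\to0$ in mean, then $T\to0$ uniformly.*

*(b) If $|\nabla T|\to0$ in mean, then $T-T(p_i)\to0$ uniformly.*

*(c) If $T\to0$ uniformly and $\Delta T$ is bounded, then $|\nabla T|^2\to0$ in mean.*

**Proof.** If $|T|\ge a>0$ at a point of $B(L)$, then $|T|\ge a/2$ on a ball of fixed radius, whose volume is comparable to $V$. This proves (a). For (b), use Buser's Poincaré inequality [Bu] on $B(L+1)$, and apply the same argument to $T$ minus its average. For (c), take a Lipschitz cutoff $\zeta$ and use
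$$\int\zeta^2|\nabla T|^2=-\int T\,\big(\zeta^2\Delta T+2\zeta\langle\nabla\zeta,\nabla T\rangle\big).\qquad\blacksquare$$

We also need the mean value inequality under a lower Ricci bound, which follows from the Sobolev inequality of [SC] by Moser iteration. If $v\ge0$ and $\Delta v\ge-Cv$ on a ball of radius at most $1$, then the supremum of $v$ on a smaller concentric ball is at most a constant times its average on the larger one. The constant does not depend on the volume.

**Lemma 3.** *On a controlled sequence, let $\xi$ be a section of $\Lambda^+$ or $\operatorname{End}\Lambda^+$. Suppose that $|\xi|$ and $|\nabla^*\nabla\xi|$ are bounded, and that $|\nabla\nabla^*\nabla\xi|\le C(1+|\nabla\xi|)$. Then $|\nabla\xi|$ is bounded, and $\int_{B(L)}|\nabla^2\xi|^2=O(V)$ for each $L$. In particular, $|\nabla R|$ is bounded.*

**Proof.** Pairing $\nabla^*\nabla\xi$ with $\zeta^2\xi$, for a cutoff $\zeta$, bounds the average of $|\nabla\xi|^2$ on unit balls. The Ricci identities give
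$$\nabla_k\nabla_k\nabla_j\xi=\nabla_j\nabla_k\nabla_k\xi+\lambda\nabla_j\xi+2F_{kj}\nabla_k\xi+(\nabla_kF_{kj})\xi .$$
The last term vanishes, and $W_-$ does not appear. So $v=1+|\nabla\xi|^2$ satisfies
$$\Delta v\ge2|\nabla^2\xi|^2-Cv .$$
The mean value inequality bounds $v$. Multiplying by $\zeta^2$, integrating, and using $|\nabla v|\le2|\nabla\xi||\nabla^2\xi|$ then gives the second estimate. $\blacksquare$

## 4. Harmonic Replacement

Let $Z_K\subset\Lambda^+$ consist of the forms whose length lies in $[\sqrt2/K,\sqrt2K]$, so that $Z_1=Z$. The correction below is elementary $L^2$ Hodge theory, of the kind used for rough conformal structures by Donaldson and Sullivan [DS].

**Proposition 4.** *Suppose that a controlled sequence carries closed 2-forms $\omega$ on $B(L_i)$ with*
$$\int_{B(L_i)}\operatorname{dist}(\omega,Z_K)^2d\mu=o(V). \tag{3}$$
*Then there are smooth closed self-dual forms $\eta$ on $B(L_i)$ with $\int_{B(L_i)}|\eta-\omega|^2=o(V)$. On each fixed ball, for large $i$, we can write*
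$$\eta=e^u\sigma,\qquad|\sigma|=\sqrt2,\qquad|u|\le\log K+o(1).$$
*Moreover, $|\nabla u|$, $|\nabla\sigma|$ and $\Delta u$ are bounded, and $\int_{B(L)}|\nabla^2\sigma|^2=O(V)$ for each $L$.*

**Proof.** In $L^2(B(L_i))$, write $2\omega^-=e+k$, where $e$ is the orthogonal projection of $2\omega^-$ to the closure of $d(C_c^\infty\Lambda^1)$. Then $e$ is weakly closed, $k$ is weakly co-closed, and $\|e\|\le2\|\omega^-\|$. Since $\omega-\star\omega=2\omega^-$, the form
$$\theta=\omega-e=\star\omega+k$$
is both closed and co-closed. It is therefore smooth, and $\eta=\theta^+$ is closed. Also
$$\|\eta-\omega\|\le3\|\omega^-\|\le3\|\operatorname{dist}(\omega,Z_K)\| .$$

The averages of $|\eta|^2$ on unit balls are thus bounded. By (2) and the mean value inequality, $|\eta|$ is bounded. Since $|\nabla R|$ is bounded, Lemma 3 applies to $\eta$.

The distance from $|\eta|$ to the interval $[\sqrt2/K,\sqrt2K]$ now has bounded gradient and tends to zero in mean. By Lemma 2(a), it tends to zero uniformly. Hence $u$ and $\sigma$ are defined, and they inherit the derivative bounds for $\eta$.

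Finally, set
$$q=\tfrac14|\nabla\sigma|^2,\qquad\kappa=\tfrac12\langle R\sigma,\sigma\rangle .$$
Pairing (2) with $\eta$ gives
$$\kappa=\lambda+q-\tfrac12\big(\Delta u+|du|^2\big), \tag{4}$$
so $\Delta u$ is bounded. $\blacksquare$

Suppose that $h_i$ is $(K,\varepsilon_i)$-close to an almost-Kähler metric with symplectic form $\omega_i$. Then $\operatorname{dist}(\omega_i,Z_K)\le CK\varepsilon_i$ pointwise. Since $\operatorname{Vol}B(L)\le Ce^{CL}V$, condition (3) holds when $\varepsilon_i\to0$, provided that $L_i\to\infty$ slowly enough. This choice of $L_i$ does not depend on the base points.

## 5. Sekigawa's Identity

Let $\eta=e^u\sigma$ be closed and self-dual, with $|\sigma|=\sqrt2$. Choose a local oriented orthonormal coframe in which
$$\sigma=\omega_1=e^{12}+e^{34},\qquad\omega_2=e^{13}+e^{42},\qquad\omega_3=e^{14}+e^{23}.$$
Define
$$N=|R\omega_2|^2+|R\omega_3|^2=2|R|^2-|R\sigma|^2 .$$
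This controls every entry of the symmetric matrix $R$ except $R_{11}=\lambda-R_{22}-R_{33}$. Therefore
$$|R-\operatorname{diag}(\lambda,0,0)|^2\le CN. \tag{5}$$

For constant $u$, the next lemma and (4) give the four-dimensional case of Sekigawa's formula [Se]; see also [AD].

**Lemma 5.** *There is a globally defined 3-form $\Theta$ with $|\Theta|\le\sqrt{2qN}$ such that*
$$d\Theta=(N+2q\kappa+E)\,d\mu,\qquad|E|\le C\,|R|\,\sqrt q\,|du| .$$

**Proof.** Write
$$\nabla\omega_1=a\otimes\omega_2+b\otimes\omega_3,\qquad\nabla\omega_2=-a\otimes\omega_1+c\otimes\omega_3,$$
so that $q=(|a|^2+|b|^2)/2$. The curvature forms are
$$F_1=dc+a\wedge b,\qquad F_2=-db+a\wedge c,\qquad F_3=da+b\wedge c,$$
and the Einstein condition gives $F_j=-R\omega_j$. (In the Kähler case, this says that $dc$ is minus the Ricci form.) Differentiating,
$$dF_2=c\wedge F_3-a\wedge F_1,\qquad dF_3=-c\wedge F_2-b\wedge F_1 .$$

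The form $\Theta=a\wedge F_3-b\wedge F_2$ is unchanged by rotations of $(\omega_2,\omega_3)$, and it obeys the stated bound. The formulas above give
$$d\Theta=F_2\wedge F_2+F_3\wedge F_3+2a\wedge b\wedge F_1=\big(N-2\langle a\wedge b,R\sigma\rangle\big)d\mu .$$

Let $J$ be the almost-complex structure with $Je^1=e^2$ and $Je^3=e^4$. Then $a\wedge\omega_2=Ja\wedge\omega_3$, so $d\eta=0$ reads
$$(Ja+b)\wedge\omega_3=-du\wedge\omega_1 .$$
Thus $|Ja+b|=|du|$. It follows that
$$a\wedge b=-a\wedge Ja+O(\sqrt q\,|du|),\qquad|a|^2=q+O(\sqrt q\,|du|).$$
Since $(a\wedge Ja)^+=\frac12|a|^2\sigma$, the lemma follows. $\blacksquare$

**Proposition 6.** *In the situation of Proposition 4, suppose that $K=1$. Let $\psi=\psi_i$ be functions supported in a fixed $B(L)$, with $|\psi|+|\nabla\psi|$ uniformly bounded. Then*
$$\int\psi\,(N+2q^2+2\lambda q)\,d\mu=-\int d\psi\wedge\Theta+o(V). \tag{6}$$

**Proof.** Here $u\to0$ uniformly, so $|du|^2\to0$ in mean by Lemma 2(c). Substitute (4) into Lemma 5, multiply by $\psi$, and integrate. The error in (6) is
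$$\int\psi\,\big(q\Delta u+q|du|^2-E\big)d\mu .$$
The last two terms contribute $o(V)$, because $q$ and $|R|$ are bounded. The first contributes $-\int\langle d(\psi q),du\rangle$. We have $\int|d(\psi q)|^2=O(V)$ by the estimate for $\nabla^2\sigma$, so this too is $o(V)$. $\blacksquare$

## 6. Obstructions to Bubbling

We now prove Theorem C. The use of a transgression form on successive annuli is borrowed from Cheeger and Tian [CT].

Suppose the theorem is false. Then there are balls $B(x_i,r_i)$, all of whose sub-balls have defect at most $1/i$, such that
$$|W_+|(x_i)>i\,(r_i^{-2}+|\lambda_i|).$$
Let $p_i$ maximize $|R|(y)\,(r_i-d(x_i,y))^2$ on the closed ball, and put $\rho_i=\frac12(r_i-d(x_i,p_i))$. Then
$$|R|\le4|R|(p_i)\ \text{ on }B(p_i,\rho_i),\qquad\rho_i^2|R|(p_i)\ge i/4,\qquad|R|(p_i)\ge i|\lambda_i| .$$

Rescale so that $|R|(p_i)=1$. We obtain a controlled sequence with $\lambda_i\to0$. If $L_i\to\infty$ slowly enough, the defect hypothesis on $B(L_i)$ provides closed forms satisfying (3) with $K=1$. Proposition 6 therefore applies.

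Set $P=N+q^2$, and pass to a subsequence for which all the limits
$$m_k=\lim_{i\to\infty}\frac1V\int_{B(2^k)}P\,d\mu,\qquad k=0,1,2,\dots$$
exist. Since $|\nabla R|$ is bounded, $|R|\ge\frac12$ on a ball of fixed radius about $p_i$. By (5) and $\lambda_i\to0$, we get $m_0>0$.

Fix $r=2^k$. Take a cutoff $0\le\zeta\le1$ which equals $1$ on $B(r)$, vanishes outside $B(2r)$, and has $|\nabla\zeta|\le1/r$. Put
$$x=\frac1V\int\zeta^4P\,d\mu,\qquad y=\frac1V\int_{B(2r)\setminus B(r)}\zeta^4P\,d\mu .$$
Since $\lambda_i\to0$, Bishop–Gromov gives $\operatorname{Vol}B(2r)\le(16+o(1))r^4V$. Also $|\Theta|\le\sqrt2P^{3/4}$. Applying (6) with $\psi=\zeta^4$, and then Hölder's inequality, we find
$$x\le4\sqrt2\;y^{3/4}\Big(\frac{\operatorname{Vol}B(2r)}{r^4V}\Big)^{1/4}+o(1)\le12\,y^{3/4}+o(1).$$

Because $y\le x$, this shows that $m_k\le12^4$ for every $k$. But it also shows that
$$m_0\le m_k\le12\,(m_{k+1}-m_k)^{3/4}.$$
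So $m_k$ increases by at least $(m_0/12)^{4/3}$ at every step. This contradiction proves Theorem C. $\blacksquare$

## 7. Limits of Kähler Metrics

We now allow $K>1$. The conformal factors need not be equicontinuous, so we need the Kähler condition to survive rather weak limits.

**Lemma 7.** *Let $(g_i,J_i)$ be smooth Kähler structures on an open subset of $\mathbb R^4$, with the $g_i$ uniformly equivalent to the Euclidean metric. Suppose that they converge almost everywhere to a smooth almost-Kähler structure $(g,J)$. Then $J$ is integrable.*

**Proof.** Let $v$ be $g$-harmonic near a small closed ball, and let $v_i$ be $g_i$-harmonic on the ball with the same boundary values. Write the two equations in divergence form, with coefficient matrices $A$ and $A_i$. Then
$$\int\langle A_i\nabla(v_i-v),\nabla(v_i-v)\rangle=\int\langle(A-A_i)\nabla v,\nabla(v_i-v)\rangle .$$
By dominated convergence, $dv_i\to dv$ in $L^2$. Hence $\alpha_i=J_idv_i$ converges in $L^2$ to $\alpha=Jdv$.

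Since $g_i$ is Kähler and $v_i$ is harmonic, $d\alpha_i$ is a primitive $(1,1)$-form, and so is anti-self-dual. For a cutoff $\zeta$, Stokes' theorem gives
$$\int\zeta^2|d\alpha_i|^2_{g_i}d\mu_{g_i}=-\int\zeta^2d\alpha_i\wedge d\alpha_i=\int2\zeta\,d\zeta\wedge\alpha_i\wedge d\alpha_i .$$
Thus $d\alpha_i$ is locally bounded in $L^2$, and converges weakly to $d\alpha$. The Hodge stars converge boundedly almost everywhere, so $d\alpha$ is anti-self-dual for $g$. In particular,
$$0=(d\alpha)^{0,2}=\pm2i\,(d\,\partial v)^{0,2}.$$

The map $\beta\mapsto(d\beta)^{0,2}$ on $(1,0)$-forms is tensorial, and is equivalent to the Nijenhuis tensor. The differentials of local harmonic coordinates span each cotangent space, so this tensor vanishes. $\blacksquare$

We next recall what happens in the exact case [De]. For $\sigma\in Z$, let $\Pi_\sigma$ be the endomorphism of $\Lambda^+$ equal to $1$ on $\sigma$ and to $-\frac12$ on $\sigma^\perp$. Set
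$$f=e^{u/2},\qquad w=\tfrac12\langle W_+\sigma,\sigma\rangle .$$
If $h$ is Einstein and $g=f^2h$ is Kähler, with Kähler form $e^u\sigma$, then
$$W_+=w\,\Pi_\sigma,\qquad d(wf^{-3})=0,\qquad\Delta f=\big(\tfrac{2\lambda}3-w\big)f. \tag{7}$$

To see this, let $s_g$ be the scalar curvature of $g$. Then $W_+^g=\frac{s_g}6\Pi_\sigma$, which gives the first equation, with $w=f^2s_g/6$. The equation $\operatorname{div}_hW_+=0$ transforms into $\operatorname{div}_g(f^{-1}W_+^g)=0$. Since $\Pi_\sigma$ is invertible and $g$-parallel, $s_g/f$ is locally constant, which is the second equation. The third is the conformal transformation law for scalar curvature.

**Proposition 8.** *Let $(M_i,h_i,p_i)$ be compact Einstein 4-manifolds with bounded Euler characteristics and $\max|R|=1$. Suppose that $h_i$ is $(K,\varepsilon_i)$-close to a Kähler metric $g_i$, where $\varepsilon_i\to0$. Apply Proposition 4 to the Kähler forms. Then there are bounded constants $c_i$ such that*
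$$W_+-c_if^3\,\Pi_\sigma\to0\ \text{ uniformly},\qquad\Delta f-\big(\tfrac{2\lambda_i}3-w\big)f\to0\ \text{ in mean}.$$

**Proof.** By Lemma 3 and Proposition 4, the function
$$T=|W_+-w\Pi_\sigma|+|d(wf^{-3})|+\big|\Delta f-(\tfrac{2\lambda}3-w)f\big|$$
is bounded. It suffices to show that $T\to0$ in mean. Lemma 2(a) and (b) then give the result, with $c_i=(wf^{-3})(p_i)$.

*The curvature concentrates on a set of small relative volume.* We use the $\epsilon$-regularity theorem of Cheeger and Tian [CT, Theorem 0.8]. It provides universal constants $\epsilon_0,C_0$ such that, on any complete Einstein 4-manifold with $|\lambda|\le3$, and for $r\le1$,
$$\int_{B(x,r)}|\mathrm{Rm}|^2\le\epsilon_0\quad\Longrightarrow\quad\sup_{B(x,r/2)}|\mathrm{Rm}|\le C_0r^{-2}.$$
No lower volume bound is required.

Fix a small $r$, and call $x$ *good* if it satisfies this hypothesis. By Gauss–Bonnet, $\int|\mathrm{Rm}|^2$ is a fixed multiple of $\chi(M_i)$. The remaining points are therefore covered by balls of radius $2r$, whose number is bounded independently of $i$ and $r$.

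By (1), the integer $2\chi+3\tau$ is positive, so $\operatorname{Vol}M_i\ge2\pi^2$. By Bishop's inequality, the diameters are bounded below. For any $x$ and any small $\rho$, there is thus a point at distance $2\rho$ from $x$. The $\rho$-ball about that point is disjoint from $B(x,\rho)$ and has comparable volume. Hence
$$\operatorname{Vol}B(x,3\rho)\ge(1+c)\operatorname{Vol}B(x,\rho).$$
Iterating gives $\operatorname{Vol}B(x,2r)\le Cr^\gamma\operatorname{Vol}B(x,1)$ for some $\gamma>0$. So the points of $B(L)$ which are not good have total volume at most $C(L)r^\gamma V$.

Since $r$ is arbitrary, it remains to prove that $T(x_i)\to0$ for any sequence of good points $x_i\in B(L)$, with $r$ fixed.

*Good points.* Pull everything back by $\exp_{x_i}$ to the tangent ball $\tilde B_{3\rho}$, where $\rho$ is a small fixed multiple of $r$. The pulled-back metrics are Einstein, have bounded curvature, and are non-collapsed. In harmonic coordinates near the origin, a subsequence converges smoothly to an Einstein metric $h$. The pulled-back forms $\eta_i$ are harmonic, with norms bounded above and below. We may therefore assume that they converge smoothly to a closed self-dual form $\eta=e^u\sigma$.

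We claim that the pulled-back Kähler forms $\omega_i$ converge to $\eta$ in $L^2$. Let $n$ be the largest number of preimages in $\tilde B_\rho$ of a point of $B(x_i,\rho)$. By lifting paths of length less than $2\rho$, we see that every point of $B(x_i,\rho)$ has at least $n$ preimages in $\tilde B_{3\rho}$. So $n\operatorname{Vol}B(x_i,\rho)\le\operatorname{Vol}\tilde B_{3\rho}$, and
$$\int_{\tilde B_\rho}|\omega_i-\eta_i|^2\le\frac{\operatorname{Vol}\tilde B_{3\rho}}{\operatorname{Vol}B(x_i,\rho)}\int_{B(x_i,\rho)}|\omega_i-\eta_i|^2\longrightarrow0 .$$

After passing to a further subsequence, $\omega_i\to\eta$ almost everywhere. The factors $\phi_i$ in the definition of closeness satisfy $\phi_i|\omega_i|\to\sqrt2$. Thus $g_i\to e^uh$ boundedly almost everywhere, and the complex structures converge almost everywhere to the almost-complex structure defined by $\sigma$. By Lemma 7, $e^uh$ is Kähler with Kähler form $\eta$. Equations (7) hold in the limit, so $T(x_i)\to0$ along this subsequence. The argument applies to every subsequence, which completes the proof. $\blacksquare$

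**Proposition 9.** *Under the hypotheses of Proposition 8, $|\lambda_i|$ is bounded away from zero for large $i$.*

**Proof.** Suppose that $\lambda_i\to0$ along a subsequence, and choose base points with $|R|(p_i)=1$. Then $|W_+|(p_i)\to1$, so $|c_i|\ge c>0$. Proposition 8 gives $\Delta f+c_if^4\to0$ in mean.

Integrate against the cutoff $\zeta$ of §6. Since $f$ is bounded below and $|\nabla f|$ is bounded, we obtain
$$\operatorname{Vol}B(r)\le\frac Cr\operatorname{Vol}B(2r)+o(V)$$
for each fixed $r\ge1$, with $C$ independent of $r$. For $r>16C$ and large $i$, this contradicts Bishop–Gromov. $\blacksquare$

## 8. The Proofs of Theorems A, B and D

Wu's theorem [Wu, L5] states that a compact, simply connected, oriented Einstein 4-manifold with $\lambda>0$ and $\det W_+>0$ is conformally Kähler. More precisely, $|W_+|^{2/3}h$ is Kähler, compatibly with the orientation, and has positive scalar curvature.

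Simple connectivity can be replaced here by $b_+(M)\ge1$. Indeed, the universal cover is compact, and by the theorem it is a Kähler surface of positive scalar curvature. It therefore has $b_+=1$. Since $b_1=0$, the number $1+b_+=(\chi+\tau)/2$ is multiplicative under the covering, so the covering is trivial.

All the manifolds below are symplectic, and so have $b_+\ge1$. Note also that if $R\equiv0$ on such a manifold, then (2) makes its self-dual harmonic forms parallel, and $h$ is Kähler.

**Proof of Theorem A.** Suppose there are counterexamples $(M_i,h_i)$ with $K$ fixed and $\varepsilon_i\to0$. Then $R\not\equiv0$, and we rescale so that $\max|R|=1$.

By [L2], a compact complex surface admitting an Einstein metric with $\lambda\ge0$ is diffeomorphic to a del Pezzo, K3, Enriques, abelian or hyperelliptic surface. Hence $\chi(M_i)\le24$, and Propositions 8 and 9 apply. In particular, $\lambda_i\ge c>0$ for large $i$. By Myers' theorem, $M_i=B(L)$ for a fixed $L$.

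Integrating the second conclusion of Proposition 8 over $M_i$, and using the first, gives
$$c_i\int f^4d\mu=\frac{2\lambda_i}3\int f\,d\mu+o(V).$$
So $c_i$ is bounded below by a positive constant. Since $\det\Pi_\sigma=\frac14$ and $W_+-c_if^3\Pi_\sigma\to0$ uniformly, we have $\det W_+>0$ everywhere for large $i$. By Wu's theorem, $h_i$ is conformally Kähler, which is a contradiction. The last assertion of the theorem is LeBrun's classification [L3]. $\blacksquare$

**Proof of Theorem B.** Suppose there are counterexamples with $\varepsilon_i\to0$, again normalized so that $\max|R|=1$. By Corollary 1, $\lambda_i\ge c>0$ for large $i$, so the diameters are bounded. Proposition 6 with $\psi=1$ gives
$$\int_{M_i}(N+2q^2+2\lambda_iq)\,d\mu=o(V).$$
Every term is non-negative, and $N=2|R|^2-|R\sigma|^2$ has bounded gradient. So $N\to0$ uniformly, and (5) yields
$$\lambda_i^{-1}W_+-\tfrac23\Pi_\sigma\to0\quad\text{uniformly}. \tag{8}$$

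For large $i$, Wu's theorem shows that $|W_+|^{2/3}h_i$ is Kähler. Since $h_i$ is not Kähler, $|W_+|$ is non-constant, and $h_i$ is homothetic to the Page metric or the Chen–LeBrun–Weber metric [L3]. Allowing for orientation, this leaves finitely many possible values for the oscillation of the scale-invariant function $|W_+|/\lambda_i$, all of them positive. That contradicts (8). $\blacksquare$

**Proof of Theorem D.** Let $M$ be obtained from its minimal model $X$ by $k\ge1$ blow-ups. Suppose that $h_i$ are Einstein metrics on $M$ which are $(K,\varepsilon_i)$-close to Kähler metrics, with $\varepsilon_i\to0$. By [L2], $\lambda_i<0$. Normalize so that $\max|R|=1$. By Proposition 9 and (1), the total volumes are bounded above.

The diameters need not be bounded, so we localize. Choose a maximal $1$-separated set $\{x_j\}$ in $(M,h_i)$, and a partition of unity $\{\zeta_j\}$ subordinate to the balls $B(x_j,2)$, with bounded gradients. The overlap of these balls is bounded.

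Apply Propositions 4 and 8 at each $x_j$, obtaining $\eta_j$, $f_j$ and $w_j$. All errors are uniform in $j$, since otherwise we could take the worst $x_j$ as base point.

If $B(x_j,2)$ meets $B(x_l,2)$, then $\eta_j$ and $\eta_l$ approximate the same Kähler form, so their difference tends to zero in mean. By Lemma 2(a) and (c), $|d\log(f_j/f_l)|\to0$ in mean. Since $\sum_jd\zeta_j=0$, it follows that
$$\sum_j\int\zeta_j\,\Delta\log f_j=-\sum_{j,l}\int\zeta_l\,\big\langle d\zeta_j,\,d\log(f_j/f_l)\big\rangle=o(1).$$

Because $W_+$ is trace-free, $\sqrt{2/3}\,|W_+|\ge-w_j$. By Proposition 8,
$$-w_j=\tfrac23|\lambda_i|+\Delta\log f_j+|d\log f_j|^2$$
up to an error which tends to zero in mean. Multiplying by $\zeta_j$, integrating and summing, we obtain
$$\int_M|W_+|\,d\mu\ge\sqrt{2/3}\,|\lambda_i|\operatorname{Vol}M-o(1).$$
The Cauchy–Schwarz inequality and (1) now give
$$2\pi^2c_1^2(M)\ge\lambda_i^2\operatorname{Vol}M-o(1).$$

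On the other hand, LeBrun's Seiberg–Witten estimate [L1] says that every metric on $M$ has $\int s^2d\mu\ge32\pi^2c_1^2(X)$. Here $s=4\lambda_i$, so $\lambda_i^2\operatorname{Vol}M\ge2\pi^2c_1^2(X)$. Letting $i\to\infty$, we get $c_1^2(M)\ge c_1^2(X)$. This contradicts $c_1^2(M)=c_1^2(X)-k$. $\blacksquare$

## 9. Concluding Remarks

The hypothesis of Theorem C cannot be imposed on the large ball alone. The parallel self-dual forms on $\mathbb R^3\times S^1$ are exact, so they can be cut off and transplanted to the Riemannian Schwarzschild metric. Large balls there have defect tending to zero, although $W_+\ne0$. On the other hand, the proof of Theorem B uses only $b_+\ge1$ and the smallness of the defect on every ball.

All our constants were obtained by contradiction, and we have no estimates for them.

We do not know whether the constant in Theorem A can be taken independent of $K$, which would make the hypothesis conformally invariant. The Kerr metrics are Ricci-flat and conformally Kähler, with a conformal factor that decays at infinity. Proposition 9 excludes such bubbles by means of the bound $K$, and a global argument would be needed to replace it.

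Nor have we shown that "Kähler" can be replaced by "almost-Kähler" in Theorem A. That would imply that every compact Einstein 4-manifold with $\lambda>0$ and a nowhere zero self-dual harmonic form is conformally Kähler, removing the curvature hypothesis from [L4]. The difficulty is the term $q\,\Delta u$ in §5, which has no evident sign once $u$ is allowed to vary.

Finally, when $\lambda<0$, the term $2\lambda q$ in (6) has the wrong sign. Extending Theorem B to that case would in particular prove the four-dimensional Goldberg conjecture, in the form that compact almost-Kähler Einstein metrics are Kähler. Corollary 1 gives only a curvature bound there.

## References

[AD] V. Apostolov and T. Drăghici, *The curvature and the integrability of almost-Kähler manifolds: a survey*, Fields Inst. Commun. 35 (2003).

[Be] A. Besse, *Einstein Manifolds*, Springer, 1987.

[Bu] P. Buser, *A note on the isoperimetric constant*, Ann. Sci. École Norm. Sup. 15 (1982).

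[CD] G. Catino and D. Dameno, *Conformal Kähler rigidity of Einstein four-manifolds*, arXiv:2607.21538.

[CT] J. Cheeger and G. Tian, *Curvature and injectivity radius estimates for Einstein 4-manifolds*, J. Amer. Math. Soc. 19 (2006).

[CLW] X. Chen, C. LeBrun and B. Weber, *On conformally Kähler, Einstein manifolds*, J. Amer. Math. Soc. 21 (2008).

[De] A. Derdziński, *Self-dual Kähler manifolds and Einstein manifolds of dimension four*, Compositio Math. 49 (1983).

[DS] S. Donaldson and D. Sullivan, *Quasiconformal 4-manifolds*, Acta Math. 163 (1989).

[Gh] P. Ghosh, *Mass and rigidity in almost Kähler geometry*, arXiv:2603.08627.

[L1] C. LeBrun, *Four-manifolds without Einstein metrics*, Math. Res. Lett. 3 (1996).

[L2] C. LeBrun, *Einstein metrics, complex surfaces, and symplectic 4-manifolds*, Math. Proc. Cambridge Philos. Soc. 147 (2009).

[L3] C. LeBrun, *On Einstein, Hermitian 4-manifolds*, J. Differential Geom. 90 (2012).

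[L4] C. LeBrun, *Einstein metrics, harmonic forms, and symplectic four-manifolds*, Ann. Global Anal. Geom. 48 (2015).

[L5] C. LeBrun, *Einstein manifolds, self-dual Weyl curvature, and conformally Kähler geometry*, Math. Res. Lett. 28 (2021).

[LO] C. LeBrun and T. Ozuch, *Desingularizations of conformally Kähler, Einstein orbifolds*, arXiv:2601.19215.

[LS] M. Li and S. Sun, *Compact toric Einstein four-manifolds*, arXiv:2610.10425.

[Oz] T. Ozuch, *Positive Einstein metrics on infinitely many four-manifolds*, arXiv:2610.08052.

[SC] L. Saloff-Coste, *Uniformly elliptic operators on Riemannian manifolds*, J. Differential Geom. 36 (1992).

[Se] K. Sekigawa, *On some compact Einstein almost Kähler manifolds*, J. Math. Soc. Japan 39 (1987).

[Wu] P. Wu, *Einstein four-manifolds with self-dual Weyl curvature of nonnegative determinant*, Int. Math. Res. Not. (2021).
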